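\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\RE}{\operatorname{Re}}
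\newcommand{\IM}{\operatorname{Im}}

\begin{document}

\title{\bf Chaotic invariant sets for Hamiltonian perturbations of\\ the dNLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We construct compact invariant sets of positive topological entropy for arbitrarily small, autonomous, semi-linear Hamiltonian perturbations of the defocusing nonlinear Schr\"odinger equation on the circle, written in Gross--Pitaevskii form. The equation has no damping, no forcing and no external parameter, and the chaotic behaviour lasts for all time. The result is a persistence theorem: if the two-mode model of the equation has a horseshoe, then a part of it with positive entropy survives the coupling to the infinitely many elliptic modes. The difficulty is that a chaotic motion drives these modes resonantly. We use a Nash--Moser scheme which, at each step, discards itineraries as well as values of the amplitude. The entropy lost in this way is summable, because the number of itineraries grows exponentially with the period, whereas a small power of the period bounds the number of modes to be controlled.

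\tableofcontents

\section{Introduction}

The subject of this paper is the defocusing nonlinear Schr\"odinger (dNLS) equation on $\T=\R/2\pi\Z$, in Gross--Pitaevskii form,
\begin{equation}\label{dNLS}
\ii\pa_t u=-\pa_x^2u-u+2|u|^2u .
\end{equation}
The term $-u$ disappears upon multiplying $u$ by $e^{-\ii t}$. Equation \eqref{dNLS} has global Birkhoff coordinates \cite{GK}. Its solutions are therefore almost periodic in time, and its compact invariant sets have zero topological entropy.

With finitely many degrees of freedom, a small Hamiltonian perturbation of an integrable system has two classical effects: most non-resonant tori survive, and resonances produce horseshoes. For the dNLS equation, Berti, Kappeler and Montalto \cite{BKM} established the first effect for finite dimensional tori of any size. Here we address the second one. It is not hard to find a horseshoe in a model with a few Fourier modes. In the PDE, however, these modes are coupled to infinitely many elliptic ones. A typical chaotic signal has continuous spectrum, so it excites the elliptic modes whatever their frequencies are, and no damping removes the energy which they receive.

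We study the autonomous Hamiltonian equations
\begin{equation}\label{NLS}
\ii\pa_t u=-\pa_x^2u-u+2|u|^2u+f(x,u),\qquad f=\pa_{\bar\zeta}p ,
\end{equation}
where $\pa_{\bar\zeta}=\frac12(\pa_{\RE\zeta}+\ii\pa_{\IM\zeta})$. The density is a finite sum
\begin{equation}\label{density}
p(x,\zeta)=p_4(x,\zeta)+p_6(x,\zeta)+p_8(x,\zeta)+\cdots ,
\end{equation}
in which $p_m$ is a real valued polynomial in $(\zeta,\bar\zeta)$, homogeneous of degree $m$, with smooth $\pi$-periodic coefficients. The linear frequencies $k^2-1$ vanish for $k=\pm1$. The \emph{two-mode system} is the Hamiltonian system on $Y=\{y=z_+e^{\ii x}+z_-e^{-\ii x}\}\cong\C^2$ given by
\begin{equation}\label{twomode}
\ii\dot z_\pm=\pa_{\bar z_\pm}H_Y,\qquad H_Y(y)=\frac1{2\pi}\int_\T\big(|y|^4+p_4(x,y)\big)\,dx .
\end{equation}
The plane $Y$ is in general not invariant under \eqref{NLS}. Our only hypothesis is:

\smallskip
\noindent{\bf (H)} {\it System \eqref{twomode} has a periodic orbit which, within its energy level, is hyperbolic and has a transverse homoclinic orbit.}
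\smallskip

We write $h_{\rm top}(\cK)$ for the topological entropy of the flow on a compact invariant set $\cK$. The main result is the following.

\begin{theorem}\label{main}
Let $p$ be of the form \eqref{density} and assume {\rm (H)}. There is $c>0$, and for each integer $\sigma\ge1$ there are $\rho_0,C>0$, with the following property. For every $0<\rho\le\rho_0$, equation \eqref{NLS} has a compact invariant set $\cK_\rho\subset H^\sigma(\T)$ such that
\[
c\rho\le\|u\|_{L^2}\le\|u\|_{H^\sigma}\le C\rho\quad\forall u\in\cK_\rho,\qquad\text{and}\qquad h_{\rm top}(\cK_\rho)\ge c\rho^2 .
\]
\end{theorem}

The hypothesis holds for explicit perturbations, as small as one wishes.

\begin{theorem}\label{example}
For every $0<a<1$ there is $b_0>0$ such that {\rm (H)} holds for
\[
p=a\cos(4x)\,|\zeta|^4+b\,(1+6\cos 4x)\RE\zeta^4,\qquad 0<|b|<b_0 .
\]
Hence the equation
\[
\ii\pa_tu=-\pa_x^2u-u+2(1+a\cos4x)|u|^2u+2b(1+6\cos4x)\,\bar u^3
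\]
has compact invariant sets of positive topological entropy in every neighbourhood of $0$ in every $H^\sigma$.
\end{theorem}

\noindent{\em Comments:}
\begin{enumerate}
\item By the variational principle \cite{KH}, $\cK_\rho$ carries an ergodic invariant measure of positive entropy. By \cite{BGKM}, the flow on $\cK_\rho$ is chaotic in the sense of Li and Yorke. Almost every solution for that measure is bounded for all time and not almost periodic.
\item Hypothesis (H) is open in $p_4$ and does not involve $p_6,p_8,\dots$. The exact vanishing of the frequencies $\pm1$ is not needed either. For a given $\rho$ one may add to $p$ a quadratic term $\nu p_2$ with $|\nu|\le\rho^4$, since the estimate \eqref{Fclose} below is unaffected. Theorem \ref{main} does not ask $p$ to be small, so it also covers focusing equations.
\item The solutions in $\cK_\rho$ follow orbits of a horseshoe of \eqref{twomode} for all $t\in\R$. We realize a set of itineraries of positive entropy, and we do not claim that all itineraries occur.
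\item Two features of \eqref{NLS} are used. The symmetry of $p$ lets us work with odd Fourier modes, for which $k^2-1\ge0$. The term $-u$ makes two modes slow at once. Since $p$ is not gauge invariant, this term cannot be removed from \eqref{NLS} without making $f$ periodic in time. Thus \eqref{NLS} perturbs the same integrable system as in \cite{BKM}, but in a rotating frame, and it does not belong to the class treated there.
\end{enumerate}

\noindent{\em Outline of the proof of Theorem \ref{main}:}
After rescaling, the elliptic frequencies become $\lambda(k^2-1)$, where $\lambda\approx\rho^{-2}$ is a parameter fixed by the amplitude. At step $n$ we have a family of approximate solutions of period $L_n$, called loops. They contain only frequencies up to $K_n\approx L_n^{1/4}$, there are at least $e^{hL_n}$ of them, and they all agree near $t=0$ up to an error $\e_n$. The step has three parts.

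First, we concatenate the loops in all possible ways. This gives approximate solutions of period $L_{n+1}$, with error of order $\e_n$.

Second, we improve them by a Newton step. This is a small divisor problem, and the bad values of $\lambda$ depend on the concatenation. No value can be expected to suit all of them. But each concatenation excludes a small set, so some $\lambda$ suits at least half of them.

Third, the improved loops no longer agree near $t=0$ with the precision $\e_{n+1}$ needed to continue. We restore this by the pigeonhole principle. At that precision a loop has at most $\exp(K_{n+1}^3)$ possible shapes near $t=0$, and we keep the most frequent one. The loss of entropy per unit time is at most $K_{n+1}^3/L_{n+1}\le K_{n+1}^{-1}$, which is summable. The selected itineraries do not accumulate energy in the elliptic modes, because they all bring these modes back to the same state.

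\medskip
\noindent{\em Related results:}
Finite dimensional KAM tori for NLS equations on the circle were found near the origin by Kuksin and P\"oschel \cite{KP}, and at any size in \cite{BKM}. Infinite dimensional tori without external parameters are due to Bernier, Gr\'ebert and Robert \cite{BGR} and to Bernier and Procesi \cite{BP}. All these sets have zero entropy.

Horseshoes and homoclinic orbits for PDEs are known in the presence of damping. See Holmes and Marsden \cite{HM1} for a forced beam, and Li, McLaughlin, Shatah and Wiggins \cite{LMSW} and Li \cite{Li} for damped and driven NLS equations; see also Berti and Carminati \cite{BC}. For conservative equations, Shatah and Zeng \cite{SZ} obtained orbits homoclinic to a centre manifold, on which the elliptic modes are not controlled. The closest earlier work is that of Giuliani, Guardia, Mart\'in and Pasquali \cite{GGMP}. They find a horseshoe in the resonant model of wave, beam and Hartree equations on $\T^2$, and follow it for long but finite times. The energy exchanges of \cite{GV,GT,CKSTT} are also finite time statements. Torres de Lizaur \cite{TL} obtained chaos for all time for the Euler equations on manifolds of high dimension, by embedding finite dimensional systems exactly. To our knowledge, Theorem \ref{main} is the first construction of a compact invariant set of positive entropy for an autonomous Hamiltonian PDE that does not come from an invariant finite dimensional subsystem.

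Several ingredients are borrowed. The approximate inverse built on a symplectic frame goes back to Zehnder \cite{Z}; see \cite{LGJV,BB2,BKM}. The use of gaps between singular sites is due to Craig and Wayne \cite{CW}, and the eigenvalue variation argument is as in Berti and Bolle \cite{BB1}. Subshifts of positive entropy were built by concatenating selected blocks in \cite{HK,Gr}, and Katok \cite{Ka} constructs horseshoes by selecting orbit segments with nearby endpoints. The new point is to use such a selection inside a Nash--Moser scheme.

\medskip
\noindent{\em Organization:}
Section \ref{sec:prereq} collects estimates for functions of long period. Section \ref{sec:setup} contains the rescaling, the facts needed about the two-mode system, and the proof of Theorem \ref{example}. In Section \ref{sec:NM} we state the iteration theorem and deduce Theorem \ref{main}. The Newton step is constructed in Section \ref{sec:inverse}, assuming a result on the normal operator which is proved in Sections \ref{sec:normal} and \ref{sec:measure}. The iteration is carried out in Section \ref{sec:iteration}.

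\medskip
\noindent{\em Notations:}
Let $\T_L=\R/L\Z$. For functions on $\T_L\times\T$, $\|u\|_j$ is the $C^j$ norm in $(t,x)$, and $\|u\|$ is the $L^2$ norm for the normalized measure. A dot denotes $\pa_t$. The projection onto the modes $e^{\ii(\tau t+kx)}$ with $|\tau|,|k|\le K$ is $P_K$, and $u$ has \emph{degree} $K$ if $P_Ku=u$. We write
\[
u\in\cO(\delta,K)\qquad\text{if}\qquad\|u\|_j\le C_j\,\delta K^j\quad\forall j\ge0 .
\]
For a disc $D$, $\theta D$ is the concentric disc with $\theta$ times its radius.

Fix an integer $r\ge\max(1000,\sigma)$. The remaining parameters are chosen in this order: a large $\ell$ and a small $\delta_*$ (in Lemma \ref{hyp}), then a large period $L_0$, and finally a large $\Lambda=\rho^{-2}$. The constants $c,C,C_j$ may depend on $p$, $r$, $\ell$. They never depend on $L_0$, $\Lambda$, the step of the iteration, or the loop.

\section{Functional analytic prerequisites}\label{sec:prereq}

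\begin{lemma}\label{basic}
Let $K\ge2$, $1\le L\le K^6$, and let $u$ be smooth on $\T_L\times\T$.
\begin{itemize}
\item[(i)] If $u$ has degree $K$, then $\|\pa_tu\|_0,\|\pa_xu\|_0\le K\|u\|_0$ and $\|u\|_0\le CL^{1/2}K\|u\|$.
\item[(ii)] $\cO(\delta,K)\,\cO(\delta',K)\subset\cO(\delta\delta',K)$. A fixed smooth function of $x$ and of elements of $\cO(1,K)$ is in $\cO(1,K)$.
\item[(iii)] If $u\in\cO(1,K)$ and $\|u\|_0\le K^{-2r}$, then $u\in\cO(K^{1-2r},K)$. The same holds for norms taken on the strip $|t|\le\ell$.
\item[(iv)] If $u\in\cO(1,K)$ and $K'\ge K^{1.1}$, then $\|u-P_{K'}u\|_j\le C_{j,m}K^{-m}$ for all $j,m$.
\item[(v)] For $d\ge1$ there is $u_d$ of degree $d$ with $\|u-u_d\|_0\le Cd^{-r}\|u\|_r$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) is Bernstein's inequality, and the Cauchy--Schwarz inequality over at most $CLK^2$ modes. Item (ii) follows from the Leibniz and chain rules. For (iii), use $\|u\|_j\le C\|u\|_0^{1-j/m}\|u\|_m^{j/m}$ with $m=2rj$. For (iv), sum the bounds $|\hat u(\tau,k)|\le C_m(K/\max(|\tau|,|k|))^m$. For (v), convolve with a dilate of a Schwartz function whose Fourier transform has compact support and equals $1$ near $0$.
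\end{proof}

We call \emph{negligible} a term bounded as in (iv). The next lemma bounds the cost of the selection. Its bound does not depend on the period.

\begin{lemma}\label{cover}
Let $D$ be a disc. Consider a set of pairs $(v,\om)$, holomorphic in $s\in2D$, where $v(s)$ has degree $K$, $\om(s)$ is a scalar, and $\|v\|_0+|\om|\le C$. If $K$ is large, the set can be divided into at most $\frac12\exp(K^3)$ classes such that, within each class,
\[
|v-v'|+|\om-\om'|\le K^{-2r-1}\qquad\text{for }|t|\le\ell,\ x\in\T,\ s\in D .
\]
\end{lemma}

\begin{proof}
Put $\delta=K^{-2r-1}/10$. By Cauchy's estimates, the Taylor polynomials in $s$ of degree $C\log K$ approximate $v$ and $\om$ within $\delta$ on $D$. By Lemma \ref{basic}(i), the Taylor polynomial in $t$ of degree $m-1$ then has error at most $C(K\ell)^m/m!$ for $|t|\le\ell$. This is less than $\delta$ for $m=\lceil10\ell K\rceil$. The approximants lie in a ball of radius $C$, for the sup norm, in a space of real dimension $d\le CK^2\log K$. Such a ball is covered by $(C/\delta)^d\le\exp(CK^2\log^2K)$ balls of radius $\delta$.
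\end{proof}

\section{Setup and preliminary estimates}\label{sec:setup}

\subsection{Rescaling}

By the symmetry of $p$, equation \eqref{NLS} preserves the condition $u(x+\pi)=-u(x)$. Let $\cH$ be the corresponding subspace of $L^2(\T)$. We regard it as a real Hilbert space, with $\la u,w\ra=\frac1{2\pi}\RE\int u\bar w\,dx$, and write $J$ for multiplication by $\ii$. Put
\[
A=-\pa_x^2-1,\qquad Y=\ker A,\qquad Z=Y^\perp .
\]
Then $A\ge8$ on $Z$. The orthogonal projections are $\pi_Y$ and $\pi_Z$.

Let $\lambda=\Lambda s$, where $\Lambda=\rho^{-2}$ and $s$ is close to $1$. The function $u(t,x)=\lambda^{-1/2}v(\om t/\lambda,x)$ solves \eqref{NLS} if and only if
\begin{equation}\label{defF}
\cF(v,\om):=\om J\dot v-\lambda Av-F(v)=0 .
\end{equation}
Here $F=F_3+\sum_{m\ge6}\lambda^{2-m/2}\pa_{\bar\zeta}p_m$ and $F_3=\pa_{\bar\zeta}(|\zeta|^4+p_4)$. On bounded sets, and with any number of derivatives in $(x,\zeta,s)$,
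\begin{equation}\label{Fclose}
F=F_3+O(\Lambda^{-1}).
\end{equation}
Since $P_K$ commutes with $J\pa_t$ and $A$,
\begin{equation}\label{smoothing}
\cF(P_Kv,\om)=P_K\cF(v,\om)+P_KF(v)-F(P_Kv).
\end{equation}

We also allow complex $s$. For this we write $v$ as the pair $(\RE v,\IM v)$ and complexify both components. Then $J$ is a real $2\times2$ matrix, $F$ is a polynomial map, and $\la\cdot,\cdot\ra$ and transposes are extended bilinearly. A \emph{family} on a disc with real centre is a holomorphic function of $s$ which is real for real $s$.

\subsection{The two-mode system}

Assume (H). By the Smale--Birkhoff theorem \cite{KH}, one energy level of \eqref{twomode} contains a compact invariant hyperbolic set $\cB$ without equilibria. The return map to a local section is conjugate on $\cB$ to an irreducible subshift of finite type with positive entropy.

\begin{lemma}\label{alphabet}
There are $h_0,\delta_0>0$ such that, for arbitrarily large integers $L_0$, there are pairs $(y^\alpha,\om^\alpha)$, indexed by a set $\cA$ with $|\cA|\ge e^{h_0L_0}$, with the following properties. Each $y^\alpha$ is an $L_0$-periodic solution of
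\begin{equation}\label{slow}
\om^\alpha J\dot y=\pi_YF_3(y)
\end{equation}
with values in $\cB$. Moreover $|\om^\alpha-1|\le1/L_0$, and $\max_t\|y^\alpha(t)-y^\beta(t)\|_{L^2}\ge\delta_0$ for $\alpha\ne\beta$.
\end{lemma}

\begin{proof}
For infinitely many $m$, the subshift has at least $e^{cm}$ points of period $m$. They give periodic solutions of \eqref{twomode} which start on the section and have a period $T\in[m/C,Cm]$. For at least $e^{cm}/(Cm^2)$ of them, $T$ lies in one interval of length $1/m$ contained in some $[L_0,L_0+1]$.

There is $\delta>0$, independent of $m$, such that two of these solutions which stay $\delta$-close for a whole period have the same itinerary, and hence coincide. Set $\om^\alpha=L_0/T$ and $y^\alpha(t)=y(t/\om^\alpha)$. On $[0,L_0]$ these time changes differ from each other by at most $1/m$, so the solutions remain separated.
\end{proof}

Since $\cB$ is compact, all derivatives of the $y^\alpha$ are bounded independently of $L_0$. Also $\|\dot y^\alpha(t)\|_{L^2}\ge c$.

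\subsection{Proof of Theorem \ref{example}}

Let $M=|z_+|^2+|z_-|^2$. Integration in $x$ gives
\[
H_Y=M^2+2|z_+z_-|^2+a\RE(z_+^2\bar z_-^2)+3b\RE\,(z_+^2+z_-^2)^2 .
\]
Make the unitary change $z_+=(w_1+w_2)/\sqrt2$, $z_-=(w_1-w_2)/(\sqrt2\,\ii)$. Then
\[
z_+^2+z_-^2=2w_1w_2,\qquad z_+\bar z_-=\IM(w_1\bar w_2)+\tfrac\ii2(|w_1|^2-|w_2|^2).
\]
With $w_j=\sqrt{I_j}\,e^{\ii\phi_j}$ and $\beta=(6-a)/4$ we obtain
\[
H_Y=\beta M^2+I_1I_2\,G(\phi_1-\phi_2)+12b\,I_1I_2\cos(2\phi_1+2\phi_2),\qquad G(\chi)=2a\sin^2\chi-(2-a)\cos^2\chi .
\]
The equations are $\dot I_j=\pa_{\phi_j}H_Y$ and $\dot\phi_j=-\pa_{I_j}H_Y$. For every $b$, the circles $\{w_2=0,\ M=1\}$ and $\{w_1=0,\ M=1\}$ are periodic orbits in the level $H_Y=\beta$.

For $b=0$, $M$ is conserved, and the system has the form of the two-mode model in \cite{CKSTT}. Since $G$ changes sign, both circles are hyperbolic. Their stable and unstable manifolds are the components of $\{M=1,\ G(\phi_1-\phi_2)=0\}$. On these,
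\[
\dot\phi_1=\dot\phi_2=-2\beta,\qquad \dot I_1=G'I_1(1-I_1),\qquad I_1I_2=\tfrac14\operatorname{sech}^2(\kappa t/2),
\]
where $\kappa=|G'|>0$. Both signs of $G'$ occur, so there are connections in both directions.

For small $b$ the circles remain hyperbolic. Within the energy level, $M$ is a coordinate transverse to the unperturbed connections, and $\dot M=-48b\,I_1I_2\sin(2\phi_1+2\phi_2)$. By the Melnikov method \cite{HM2}, the difference of the values of $M$ on the unstable and the stable manifold is
\[
-12b\sin\theta\int_\R\operatorname{sech}^2(\kappa t/2)\cos(8\beta t)\,dt+O(b^2)
\]
in $C^1$. Here $\theta$ is the value of $2\phi_1+2\phi_2$ at $I_1=\frac12$. The integral equals $\frac2\kappa\,\pi\Omega/\sinh(\pi\Omega/2)$ with $\Omega=16\beta/\kappa$, so it is positive. The zeros in $\theta$ are therefore simple. For small $b\ne0$ there are transverse heteroclinic orbits in both directions, and the inclination lemma \cite{KH} gives (H). \qed

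\section{Nash--Moser theorem}\label{sec:NM}

Take $L_0$ and $\cA$ from Lemma \ref{alphabet}, and define
\begin{equation}\label{scales}
K_0=L_0^{1/4},\qquad K_{n+1}=K_n^{5/4},\qquad \e_n=K_n^{-2r},\qquad \delta_n=\sum_{m\le n}K_m^{-1}.
\end{equation}
Let $L_{n+1}$ be a multiple of $L_n$ in $[K_{n+1}^4,2K_{n+1}^4]$. We take $L_0$ so large that $\delta_n\le\min(\delta_*,h_0,\delta_0)/4$ for all $n$. A \emph{word} is a finite sequence $w=(w_j)$ in $\cA$, extended periodically to $j\in\Z$.

\begin{definition}\label{follow}
A family $(v,\om)$ on a disc $D$ \emph{follows the word $w$ with accuracy $\delta$} if, for all $s\in D$ and $j\in\Z$,
\[
\|v-y^{w_j}\|_{r+2}\le\delta\quad\text{on }[jL_0-\ell,(j+1)L_0+\ell]\times\T,
\]
and $\|\pa_sv\|_2$, $|\om-1|$, $|\pa_s\om|$ are at most $\delta$.
\end{definition}

\begin{theorem}[Nash--Moser]\label{iter}
Let $L_0$ be large and $\Lambda\ge\Lambda_0(L_0)$. For every $n\ge0$ there are:
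\begin{itemize}
\item a disc $D_n=\{|s-s_n|<K_n^{-40}\}$ with real centre, where $s_0=1$ and $\overline{D_{n+1}}\subset D_n$;
\item a set $\cW_n$ of words of length $L_n/L_0$;
\item families $\om_n$ and $v_w$, $w\in\cW_n$, on $D_n$.
\end{itemize}
For $s\in D_n$ and $w,w'\in\cW_n$ they satisfy:
\begin{itemize}
\item[$(NM1)_n$] $v_w$ is $L_n$-periodic, has degree $K_n$, and $(v_w,\om_n)$ follows $w$ with accuracy $\delta_n$;
\item[$(NM2)_n$] $\|\cF(v_w,\om_n)\|_0\le\e_n$;
\item[$(NM3)_n$] $|v_w-v_{w'}|\le\e_n$ for $|t|\le\ell$, $x\in\T$;
\item[$(NM4)_n$] $|\cW_n|\ge\exp\big((h_0-\delta_n)L_n\big)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $s=\lim s_n$, which is real and lies in every $D_n$. Restrict $n$ to a subsequence along which $\om_n(s)\to\om$. Let $\mathcal S$ be the set of all limits, in $C^{r+1}_{\rm loc}(\R\times\T)$, of sequences $v_{w^i}(\cdot+t_i)$ with $w^i\in\cW_{n_i}$, $n_i\to\infty$ and $t_i\in\R$.

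By $(NM1)$, the loops are bounded in $C^{r+2}$. So $\mathcal S$ is nonempty, compact and invariant under time translations. By $(NM2)$, its elements solve $\cF(v,\om)=0$ on all of $\R$. Solutions in $H^\sigma$ are unique, so $\cK=\{v(0):v\in\mathcal S\}$ is a compact invariant subset of $H^\sigma$ for \eqref{defF}. It lies in a small neighbourhood of $\cB$, hence away from $0$.

Fix $m$, and let $\Sigma_{m,n}$ be the set of blocks of $m$ consecutive letters which occur in some word of $\cW_n$. Cutting words into blocks gives
\[
|\cW_n|\le|\Sigma_{m,n}|^{L_n/(mL_0)+1}.
\]
Along a further subsequence, $\Sigma_{m,n}$ is a fixed set $\Sigma_m$. By $(NM4)$, $|\Sigma_m|\ge\exp(h_0mL_0/2)$.

For each block $(\alpha_0,\dots,\alpha_{m-1})\in\Sigma_m$, translate loops which contain it and pass to a limit. This yields $v\in\mathcal S$ with $|v-y^{\alpha_j}|\le\delta_0/4$ on $[jL_0,(j+1)L_0]$ for $0\le j<m$. By Lemma \ref{alphabet}, the solutions attached to two different blocks are at $L^2$ distance at least $\delta_0/2$ at some time in $[0,mL_0]$. Since $m$ is arbitrary, the entropy of \eqref{defF} on $\cK$ is at least $h_0/2$.

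Set $\cK_\rho=\lambda^{-1/2}\cK$. Returning to the original time multiplies the entropy by $\om/\lambda\ge\rho^2/2$.
\end{proof}

\section{Approximate right inverse}\label{sec:inverse}

In Sections \ref{sec:inverse}, \ref{sec:normal} and \ref{sec:measure} we fix $n$ and write
\[
N=K_n,\quad K=N^{9/8},\quad K_+=N^{5/4},\quad L=L_{n+1}\le2N^5,\quad \e=N^{-2r},\quad D'=\tfrac12D_n .
\]
We consider a family $(v,\om)$ on $D'$ with the following properties.

\smallskip
\noindent{\bf (A)} {\it $v$ is $L$-periodic, and $(v,\om)$ follows some word with accuracy $\delta_*$. Moreover $v,\dot v,\ddot v\in\cO(1,N)$, and $e:=\cF(v,\om)\in\cO(\e N,N)$.}
\smallskip

The linearized operator is $\cL=\om J\pa_t-\lambda A-V$, where $V=dF(v)$ is multiplication by a symmetric matrix. Differentiating $e$ in time gives $\cL\dot v=\dot e$.

\subsection{Coordinates near a loop}

We first separate the two neutral directions, time translation and energy. Let $X=\pi_Y\dot v=(X_+,X_-)\in\C^2$, which is bounded away from $0$. Define
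\[
\nu=\frac{JX}{\la X,X\ra},\qquad E=\frac{(-\bar X_-,\bar X_+)}{\la X,X\ra^{1/2}} .
\]
The vectors $E$ and $JE$ are orthonormal, and orthogonal to $X$ and $JX$. These formulas are real analytic, so they extend to complex $s$. For $\xi\in\R^2$ write $\xi E=\xi_1E+\xi_2JE$.

Let $\cN=\R^2\oplus Z$. On $\R^2$, $J$ is the standard complex structure and $A=0$. For $\eta=(\xi,z)\in\cN$ put
\[
T\eta=\xi E+z-\la J\dot v,z\ra\,\nu .
\]
From the definitions,
\begin{equation}\label{frame}
\la J\dot v,\nu\ra=1,\qquad T^*J\dot v=T^*J\nu=0,\qquad T^*JT=J,\qquad T^*AT=A,\qquad A\nu=0 .
\end{equation}
For each $t$, the map $(a,b,\eta)\mapsto h=a\dot v+b\nu+T\eta$ is an isomorphism from $\R^2\oplus\cN$ onto $\cH$. It and its inverse are uniformly bounded, and $b=\la J\dot v,h\ra$. The \emph{normal operator} is
\begin{equation}\label{normal}
\cL^\perp:=T^*\cL T=\om J\pa_t-\lambda A-W,\qquad W=T^*VT-\om T^*J\dot T .
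\end{equation}
Differentiating $T^*JT=J$ shows that $W$ is symmetric. By (A), $\|W\|+\|\pa_sW\|\le C$ in operator norm.

In Fourier expansions on $\T_L$ with values in $\cN$, we give the component $\xi$ the spatial index $k=1$. In Section \ref{sec:normal} we choose a number $\tau_*\in[K,2K]$, independent of $s$. Let $P$ be the projection onto the modes with $|\tau|\le\tau_*$ and $|k|\le K$, and let
\[
\cM(s)=P\cL^\perp P,
\]
acting on the range of $P$. This space has dimension at most $CLK^2\le CN^{29/4}$. Call a real $s\in D'$ \emph{good} for $v$ if $\cM(s)$ is invertible and $\|\cM(s)^{-1}\|\le N^{48}$.

\begin{theorem}[Invertibility of the normal operator]\label{inv}
Assume {\rm (A)}.
\begin{itemize}
\item[(i)] The real $s\in D'$ which are not good form a set of measure at most $CN^{-40-3/4}$.
\item[(ii)] Let $s_*$ be good, $s\in D'$ and $|s-s_*|\le2N^{-50}$. Then $\|\cM(s)^{-1}\|\le2N^{48}$. If $g$ has degree $K/2$ and $\eta=\cM(s)^{-1}g$, then
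\begin{equation}\label{edge}
\|\cL^\perp\eta-g\|\le CK^{-r/2}\|\eta\| .
\end{equation}
\end{itemize}
\end{theorem}

Item (ii) is proved in Section \ref{sec:normal} and item (i) in Section \ref{sec:measure}.

\subsection{The Newton step}

\begin{proposition}\label{newton}
Assume {\rm (A)}, and let $s_*\in\frac14D_n$ be good for $v$. On the disc $|s-s_*|<2N^{-50}$ there is a family $(v_+,\om_+)$, with $v_+$ of period $L$ and degree $K_+$, such that
\[
\|v_+-v\|_{r+2}+|\om_+-\om|\le N^{-r/2},\qquad\|\cF(v_+,\om_+)\|_0\le\tfrac12K_+^{-2r}.
\]
\end{proposition}

\begin{proof}
We look for $h=a\dot v+b\nu+T\eta$ and a constant $\hat\om$ such that
\[
\cR=e+\cL h+\hat\om J\dot v
\]
is small. We have $\la\cL h,\dot v\ra=\om\frac d{dt}\la Jh,\dot v\ra+\la h,\cL\dot v\ra$. Put $q=\om J\dot\nu-V\nu$. Then \eqref{frame} gives
\begin{align}
\la\cR,\dot v\ra&=\la e,\dot v\ra-\om\dot b+\la h,\dot e\ra,\label{R1}\\
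T^*\cR&=T^*(e+bq)+\cL^\perp\eta+aT^*\dot e,\label{R2}\\
\la\cR,\nu\ra&=\om\dot a+\hat\om+\big\la e+bq+(\om J\dot T-VT)\eta,\nu\big\ra+a\la\dot e,\nu\ra .\label{R3}
\end{align}
We solve this triangular system, leaving out the terms with $\dot e$. By Lemma \ref{basic}(ii), all coefficients are in $\cO(1,N)$.

The function $\la e,\dot v\ra$ is a constant multiple of the time derivative of the Hamiltonian along $v$. It therefore has zero mean. Let $b$ be the periodic solution of $\om\dot b=\la e,\dot v\ra$ with $b(0)=0$. Then $b$ and $g=-T^*(e+bq)$ are in $\cO(\e N^6,N)$.

Next let $\eta=\cM^{-1}P_{K/2}\,g$. By Theorem \ref{inv}(ii) and Lemma \ref{basic}(i),
\[
\|\eta\|\le C\e N^{54},\qquad\eta\in\cO(\e N^{58},K).
\]
By Lemma \ref{basic}(iv), $g-P_{K/2}\,g$ is negligible.

Finally choose $\hat\om$, and a periodic $a$ with $a(0)=0$, so that the first three terms on the right of \eqref{R3} add up to zero. Then
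\[
|\hat\om|\le C\e N^{58},\qquad a,\ h\in\cO(\e N^{63},K).
\]

The left hand sides of \eqref{R1}--\eqref{R3} control $\cR$. Hence, by \eqref{edge},
\[
\|\cR\|\le C\e^2N^{65}+C\e N^{54-9r/16}.
\]
The difference $\cF(v+h,\om+\hat\om)-\cR$ equals $\hat\om J\dot h+O(\|h\|_0^2)$, so it is at most $C\e^2N^{126}$.

Set $v_+=P_{K_+}(v+h)$ and $\om_+=\om+\hat\om$. Since $v+h\in\cO(1,K)$ and $K_+=K^{10/9}$, the function $v_+-v-h$ is negligible, and so is the sum of the last two terms in \eqref{smoothing}. Passing from the $L^2$ norm to the sup norm by Lemma \ref{basic}(i) costs a factor at most $N^4$. Thus
\[
\|\cF(v_+,\om_+)\|_0\le C\e\big(\e N^{130}+N^{58-9r/16}\big)\le\tfrac12\e N^{-r/2}=\tfrac12K_+^{-2r},
\]
because $r\ge1000$ and $N$ is large. Also
\[
\|v_+-v\|_{r+2}+|\hat\om|\le C\e N^{63}K^{r+2}\le N^{-r/2}.
\]
Every operation above is holomorphic in $s$ and preserves reality for real $s$.
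\end{proof}

\section{Analysis of the normal operator}\label{sec:normal}

\subsection{The hyperbolic block}

Let $W_{\xi\xi}$ be the block of $W$ acting on $\R^2$, and put $\cL_\xi=\om J\pa_t-W_{\xi\xi}$.

\begin{lemma}\label{hyp}
Let $\ell$ be large and $\delta_*$ small. There is $c_1>0$ such that, for real $s$ and all $\xi=P\xi$,
\[
\|P\cL_\xi\xi\|\ge c_1\|\xi\| .
\]
\end{lemma}

\begin{proof}
Apply the construction of Section \ref{sec:inverse} to the solution $y^\alpha$ of \eqref{slow}, with $Y$ in place of $\cH$. This gives a matrix $W^\alpha(t)$. By \eqref{R1}--\eqref{R3} with $e=0$, the equation $\om^\alpha J\dot\xi=W^\alpha\xi$ is the variational equation along $y^\alpha$, within the energy level and modulo the flow direction.

Since $\cB$ is hyperbolic, this equation has an exponential dichotomy on $\R$, with constants depending only on $\cB$. Its Green function is bounded by $Ce^{-c|t-t'|}$. So, for compactly supported $\xi$,
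\begin{equation}\label{dich}
\|(J\pa_t-W^\alpha/\om^\alpha)\xi\|_{L^2(\R)}\ge c_0\|\xi\|_{L^2(\R)} .
\end{equation}

Take functions $\chi_i$ on $\T_L$, supported in intervals of length at most $\ell$, with $\sum\chi_i^2=1$ and $\sum\dot\chi_i^2\le C\ell^{-2}$. By Definition \ref{follow} and \eqref{Fclose}, on the support of each $\chi_i$ the matrix $W_{\xi\xi}/\om$ is within $C(\delta_*+\Lambda^{-1})$ of some $W^\alpha/\om^\alpha$. Apply \eqref{dich} to $\chi_i\xi$ and sum the squares. This gives
\[
c_0\|\xi\|\le2\|\cL_\xi\xi\|+C(\ell^{-1}+\delta_*+\Lambda^{-1})\|\xi\|,
\]
with $C$ independent of $\ell$ and $\delta_*$. We fix $\ell$ and $\delta_*$ so that $\|\cL_\xi\xi\|\ge\frac{c_0}4\|\xi\|$ for large $\Lambda$.

If $\xi=P\xi$, then $\|\dot\xi\|\le C(\|P\cL_\xi\xi\|+\|\xi\|)$. Therefore
\[
\|(1-P)\cL_\xi\xi\|=\|(1-P)W_{\xi\xi}\xi\|\le K^{-1}\|\pa_t(W_{\xi\xi}\xi)\|\le CK^{-1}\big(\|P\cL_\xi\xi\|+\|\xi\|\big).
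\]
The claim follows for large $K$.
\end{proof}

\subsection{Choice of the truncation}

On the mode $(\tau,k)$, the operator $\mathcal D=\om J\pa_t-\lambda A$ is normal, with eigenvalues $\pm\om\tau-\lambda(k^2-1)$. We place the edge of the truncation in a gap between the singular sites.

Evaluate the numbers $\lambda(k^2-1)/\om$, for odd $k\ge1$, at the centre $s_n$. If $\Lambda\ge1000$, at most $1+K^{1/2}/10$ of them lie in $[0,3K]$. Their $K^{1/2}$-neighbourhoods have total length less than $K$. We choose $\tau_*\in[K,2K]$ outside these neighbourhoods.

Let $d=K^{1/2}/(2r+2)$. For $-1\le j\le r+1$, let $P^j$ be the projection onto the modes with $|\tau|\le\tau_*-jd$ and $|k|\le K-jd$. Thus $P^0=P$.

\begin{lemma}\label{gap}
For all $s\in D'$ the following hold.
\begin{itemize}
\item[(i)] On the range of $P-P^{r+1}$, $\|\mathcal D^{-1}\|\le4K^{-1/2}$.
\item[(ii)] $\|(1-P^{j})WP^{j+1}\|\le Cd^{-r}$ for $-1\le j\le r$.
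\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\Lambda(k^2-1)\ge10K$, the eigenvalues have modulus at least $K$. This covers all $|k|>K/2$. For the other modes in question, $|\tau|$ is within $\frac12K^{1/2}$ of $\tau_*$. At $s=s_n$ the eigenvalues then have modulus at least $\frac12\om K^{1/2}$, and on $D'$ they move by at most $CKN^{-40}$.

(ii) The map $T$ differs from $(\xi,z)\mapsto z$ by an operator of finite rank. So $W$ is the sum of $\pi_ZV\pi_Z$ and a fixed number of operators $\la f_i(t),\cdot\ra\,g_i(t)$. The functions $V,f_i,g_i$ are bounded in $C^r$, because $v$ is bounded in $C^{r+2}$. Replace them by the approximations of degree $d/2$ from Lemma \ref{basic}(v). This changes $W$ by $O(d^{-r})$ in norm, and the new operator maps the range of $P^{j+1}$ into the range of $P^j$.
\end{proof}

\subsection{Proof of Theorem \ref{inv}(ii)}

On the range of $P$ we have $\lambda A=\om J\pa_t-PW-\cM$. Hence $\|\Lambda A\,\cM(s_*)^{-1}\|\le CKN^{48}$. Since $\pa_s\om$ and $\pa_sW$ are bounded,
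\[
\big\|(\cM(s)-\cM(s_*))\,\cM(s_*)^{-1}\big\|\le C|s-s_*|KN^{48}\le CN^{-7/8}.
\]
A Neumann series gives $\|\cM(s)^{-1}\|\le2N^{48}$.

Let $Q_j=P-P^j$. For $1\le j\le r$ we have $Q_jg=0$, and so $\mathcal DQ_j\eta=Q_jW\eta$. Write $\eta=Q_{j+1}\eta+P^{j+1}\eta$. Lemma \ref{gap} gives
\[
\|Q_j\eta\|\le Cd^{-1}\big(\|Q_{j+1}\eta\|+d^{-r}\|\eta\|\big).
\]
Iterating from $j=1$ to $j=r$ yields $\|Q_1\eta\|\le Cd^{-r}\|\eta\|$. Finally $\cL^\perp\eta-g=-(1-P)W\eta$. By Lemma \ref{gap}(ii) with $j=0$, its norm is at most $C\|Q_1\eta\|+Cd^{-r}\|\eta\|$. This proves \eqref{edge}. \qed

\section{Nash--Moser iteration}\label{sec:iteration}

We prove Theorem \ref{iter} by induction.

\medskip
\noindent{\em Initial step.}
For $\alpha\in\cA$ put
\[
u^\alpha=y^\alpha-\lambda^{-1}A^{-1}\pi_ZF_3(y^\alpha),\qquad v^\alpha=P_{K_0}u^\alpha .
\]
By \eqref{slow} and \eqref{Fclose}, $\cF(u^\alpha,\om^\alpha)=O(\Lambda^{-1})$. All derivatives of $u^\alpha$ are uniformly bounded. So Lemma \ref{basic}(iv), with $K=K_0^{0.9}$, shows that $v^\alpha-u^\alpha$ and $P_{K_0}F(u^\alpha)-F(v^\alpha)$ are negligible.

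Take $L_0$ large and then $\Lambda$ large. By \eqref{smoothing}, on $2D_0$ we have $\|\cF(v^\alpha,\om^\alpha)\|_0\le\e_0/2$, and $(v^\alpha,\om^\alpha)$ follows the one-letter word $\alpha$ with accuracy $K_0^{-1}$.

Apply Lemma \ref{cover}. Let $\cW_0$ be a largest class, and let $\om_0$ be the frequency of one of its members. Replacing $\om^\alpha$ by $\om_0$ changes $\cF$ by at most $C\e_0/K_0$. Moreover $|\cW_0|\ge\exp(h_0L_0-K_0^3)$, and $K_0^3=L_0/K_0$. This proves $(NM1)_0$--$(NM4)_0$.

\medskip
\noindent{\em Inductive step.}
Assume $(NM1)_n$--$(NM4)_n$, and use the notation of Section \ref{sec:inverse}.

\smallskip
\noindent{\em Step 1: concatenation.}
Let $w\in\cW_n$ and $e_w=\cF(v_w,\om_n)$. By Lemma \ref{basic}(i), $v_w,\dot v_w,\ddot v_w\in\cO(1,N)$. The function
\[
\lambda Av_w=\om_nJ\dot v_w-F(v_w)-e_w
\]
is bounded uniformly in $\Lambda$ and has degree $N$. Hence it is in $\cO(1,N)$, and so is $e_w$. By Lemma \ref{basic}(iii), $(NM2)_n$ and $(NM3)_n$,
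\begin{equation}\label{small}
e_w\in\cO(\e N,N),\qquad v_w-v_{w'}\in\cO(\e N,N)\ \text{ on }|t|\le\ell .
\end{equation}

Let $m=L/L_n$. For each of the $|\cW_n|^m$ words ${\bf w}=w^0w^1\cdots w^{m-1}$ with $w^i\in\cW_n$, we define an $L$-periodic family $v$. Fix a smooth function $\chi$ which equals $0$ for $t\le-1$ and $1$ for $t\ge1$. On $[iL_n+1,(i+1)L_n-1]$ set $v=v_{w^i}$. For $|t-iL_n|\le1$, with $i$ taken modulo $m$, set
\[
v=v_{w^{i-1}}+\chi(t-iL_n)\,(v_{w^i}-v_{w^{i-1}}).
\]
On such a junction, abbreviating the two loops by $v_1$ and $v_2$,
\[
\cF(v,\om_n)=(1-\chi)\big(e_1+F(v_1)\big)+\chi\big(e_2+F(v_2)\big)-F(v)+\om_n\dot\chi\,J(v_2-v_1).
\]
By \eqref{small}, $\cF(v,\om_n)\in\cO(\e N,N)$ and $v,\dot v,\ddot v\in\cO(1,N)$. Also
\[
\|v-v_{w^i}\|_{r+2}\le C\e N^{r+3}\qquad\text{on }[iL_n-\ell,(i+1)L_n+\ell]\times\T .
\]
On $D'$, Cauchy's estimate bounds the $s$-derivative of this difference by $C\e N^{r+43}$. Therefore $(v,\om_n)$ follows ${\bf w}$ on $D'$ with accuracy $\delta_n+N^{-r/2}$, and (A) holds.

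\smallskip
\noindent{\em Step 2: choice of the amplitude.}
The real points of $\frac14D_n$ form an interval of length $\frac12N^{-40}$. By Theorem \ref{inv}(i), for each ${\bf w}$ the points which are not good fill a proportion at most $CN^{-3/4}<\frac12$ of it. Averaging over ${\bf w}$, we find a point $s_{n+1}$ of this interval which is good for at least half of the words. We discard the other words.

The disc $D_{n+1}$ has centre $s_{n+1}$ and radius $K_+^{-40}=N^{-50}$. For each remaining word, Proposition \ref{newton} gives a family $(v_+,\om_+)$ on $2D_{n+1}\subset D'$. By Cauchy's estimate, it follows ${\bf w}$ on $D_{n+1}$ with accuracy
\[
\delta_n+CN^{50-r/2}\le\delta_{n+1}.
\]

\smallskip
\noindent{\em Step 3: selection.}
Apply Lemma \ref{cover}, with degree $K_+$ and the disc $D_{n+1}$, to the pairs $(v_+,\om_+)$. Let $\cW_{n+1}$ be the set of words in a largest class. Put $v_{\bf w}=v_+$, and let $\om_{n+1}$ be the frequency of one member of the class.

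Then $(NM1)_{n+1}$ and $(NM3)_{n+1}$ hold. Replacing $\om_+$ by $\om_{n+1}$ changes $\cF$ by at most $C\e_{n+1}/K_+$, which gives $(NM2)_{n+1}$. Finally
\[
|\cW_{n+1}|\ge|\cW_n|^m\exp(-K_+^3)\ge\exp\big((h_0-\delta_n-K_+^{-1})L\big),
\]
since $L\ge K_+^4$. This is $(NM4)_{n+1}$. \qed

\section{Measure estimate}\label{sec:measure}

It remains to prove Theorem \ref{inv}(i). For real $s$, $\cM(s)$ is a symmetric matrix which depends analytically on $s$. By Rellich's theorem, its eigenvalues $\mu(s)$ and normalized eigenvectors $\eta(s)=(\xi,z)$ can be chosen analytic. In this section $(\cdot,\cdot)$ is the scalar product of $L^2(\T_L;\cN)$, and a prime denotes $\pa_s$.

\begin{lemma}\label{mono}
Let $\Lambda$ be large. If $|\mu(s)|\le c_1/2$, then $\mu'(s)\le-1$.
\end{lemma}

\begin{proof}
The $\R^2$ component of the eigenvalue equation is $P\cL_\xi\xi=\mu\xi+PW_{\xi z}z$. By Lemma \ref{hyp}, $\frac12c_1\|\xi\|\le C\|z\|$. Since $\|\eta\|=1$, it follows that $\|z\|\ge c$. In other words, an eigenvector with a small eigenvalue has a definite part in the elliptic modes.

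Next,
\[
\mu'=\om'(J\pa_t\eta,\eta)-\Lambda(A\eta,\eta)-(W'\eta,\eta),
\qquad
\om(J\pa_t\eta,\eta)=\mu+\Lambda s(A\eta,\eta)+(W\eta,\eta).
\]
Substituting the second identity in the first gives
\[
\mu'=-\Lambda\Big(1-\frac{s\om'}\om\Big)(A\eta,\eta)+\frac{\om'}\om\big(\mu+(W\eta,\eta)\big)-(W'\eta,\eta).
\]
We have $|s\om'/\om|\le\frac12$, $(A\eta,\eta)\ge8\|z\|^2$ and $\|W\|+\|W'\|\le C$. Hence
\[
\mu'\le-4c^2\Lambda+C\le-1 . \qedhere
\]
\end{proof}

By Lemma \ref{mono}, each eigenvalue crosses the interval $[-N^{-48},N^{-48}]$ at most once, with speed at least $1$. The set of $s$ for which it lies in this interval thus has measure at most $2N^{-48}$. There are at most $CN^{29/4}$ eigenvalues. So the values of $s$ which are not good have measure at most
\[
CN^{29/4-48}=CN^{-40-3/4}.
\]
This proves Theorem \ref{inv}(i), and completes the proof of Theorem \ref{main}. \qed

\end{document}
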